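\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\defeq}{\mathrel{\mathop:}=}

\begin{document}

\title[Absolutely minimizing extensions in normed planes]{Optimal regularity of absolutely minimizing Lipschitz extensions in normed planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Absolute minimizers, Aronsson equation, optimal regularity, Hill's equation.}
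\subjclass[2020]{35J70, 35B65, 49N60}

\begin{abstract}
We determine the optimal H\"older exponent for the gradient of absolutely minimizing Lipschitz extensions with respect to an arbitrary norm on $\R^2$. Given $\alpha\in(0,1)$, all such functions are locally $C^{1,\alpha}$ if and only if
\[
\alpha\le\min\left\{\frac13,\frac1{\Lambda-1}\right\}\quad\text{and the norm is }C^{1,\frac{2\alpha}{1-\alpha}}\text{ away from the origin}.
\]
Here $\Lambda$ is the second nonzero eigenvalue of a Hill operator attached to the dual unit circle. For the $\ell^q$ norm the optimal exponent is $1/(2\max\{q,q'\}-1)$. For every $C^1$ norm we also obtain an explicit modulus of continuity for the gradient, the sharp growth at critical points and a sharp Liouville theorem.

The optimal exponent was known for the Euclidean norm, where it equals $1/3$. That value turns out to fail for smooth norms arbitrarily close to the Euclidean one.
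\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

\subsection{Motivation and purpose}

A Lipschitz function on the boundary of a domain usually has many extensions with the same Lipschitz constant. Aronsson \cite{Ar67} proposed to select one by requiring optimality on every subdomain. Given a norm $\|\cdot\|$ on $\R^n$ and an open set $\Omega$, a function $u\in C(\Omega)$ is \emph{absolutely minimizing} if
\[
\Lip(u,V)=\Lip(u,\partial V)\qquad\text{for every open }V\subset\subset\Omega,
\]
the Lipschitz constants being computed with $\|\cdot\|$. If $H$ is the dual norm, the formal Euler--Lagrange equation is
\begin{equation}\label{eq.aronsson}
D^2u\,DH(Du)\cdot DH(Du)=0.
\end{equation}
For the Euclidean norm this is the infinity Laplace equation. Uniqueness for the Dirichlet problem is due to Jensen \cite{Je} in that case, and the theory for arbitrary norms is developed by Aronsson, Crandall and Juutinen in \cite{ACJ}.

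The regularity theory has been guided by the Euclidean solution $|x_1|^{4/3}-|x_2|^{4/3}$ of \cite{Ar84}, whose gradient is exactly $\frac13$-H\"older continuous. In the Euclidean plane, Savin \cite{Sa} proved $C^1$ regularity and Evans and Savin \cite{ES} proved $C^{1,\alpha}$ regularity for a small $\alpha$. The exponent $\frac13$ was reached recently by Xu \cite{Xu}, through inverse mean curvature flow. Brustad \cite{Br} obtained it under an injectivity condition on the gradient. In higher dimensions, everywhere differentiability is proved in \cite{EvSm}, and a $C^{1,\alpha}$ estimate with a non-explicit exponent in \cite{OAI}.

Less is known outside the Euclidean setting. Wang and Yu \cite{WY} proved planar $C^1$ regularity for uniformly convex Hamiltonians of class $C^2$. Peng, Wang and Zhou \cite{PWZ} extended this to convex coercive Hamiltonians that are not constant on any segment. For norms, their condition says that $\|\cdot\|$ is $C^1$ away from the origin. This leaves the following question: \emph{for which norms is the gradient H\"older continuous, and with what optimal exponent?} Our purpose is to answer it for every norm on $\R^2$, endpoint included.

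\subsection{General norms and their difficulties}\label{sec.norms}

Equation \eqref{eq.aronsson} diffuses in a single direction, and loses its meaning where $Du=0$. For a general norm, $H$ may also have corners, and the curvature of its unit circle is only a measure, which need not be doubling. We now describe the two features of this measure that govern regularity.

Parametrize $\{H=1\}$ counterclockwise by a Lipschitz curve $\gamma:\R\to\R^2$ with $\det(\gamma,\gamma')=1$. If $\ell$ is the area of $\{H\le1\}$, then $\gamma(s+\ell)=-\gamma(s)$. By convexity,
\begin{equation}\label{eq.kappa}
\gamma''=-\kappa\gamma
\end{equation}
for a nonnegative $\ell$-periodic measure $\kappa$. Regularity of a norm will always mean regularity away from the origin. If $\|\cdot\|$ is $C^1$, then $\{H=1\}$ contains no segment, so $\kappa$ has full support. In that case the nondecreasing functions
\begin{equation}\label{eq.omega}
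k(h)\defeq\inf_{a\in\R}\kappa\big((a,a+h)\big),\qquad \omega(h)\defeq h\,k(h)^2
\end{equation}
are positive for $h>0$. They control the behavior of solutions where $Du\ne0$.

The behavior at critical points depends on the whole unit circle, through Hill's equation
\begin{equation}\label{eq.hill}
f''=-\lambda\kappa f.
\end{equation}
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues on $\T\defeq\R/\ell\mathbb Z$, that is, the min-max values of $\int_\T (f')^2\,ds\big/\int_\T f^2\,d\kappa$ on $W^{1,2}(\T)$. We set
\[
\Lambda\defeq\lambda_2.
\]
We will see that $\lambda_1>1$. For the Euclidean norm $\ell=\pi$, $\kappa=ds$, $\omega(h)=h^3$ and $\lambda_1=\lambda_2=4$. For smooth norms, the $\lambda_i$ form the even spectrum of the planar Hilbert--Brunn--Minkowski operator of \cite{KM}.

\subsection{Statement of the results}

Throughout, $|\cdot|$ is the Euclidean norm and $B_r$ is the Euclidean disc of radius $r$ centered at $0$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the norm.

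\begin{thm}[{\bf Optimal regularity}]\label{thm.main}
Let $\|\cdot\|$ be any norm on $\R^2$ and let $0<\alpha<1$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item Every absolutely minimizing function on an open subset of $\R^2$ is locally $C^{1,\alpha}$.
\item There is a constant $C$ such that every bounded absolutely minimizing function $u$ in $B_2$ satisfies
\[
[Du]_{C^{0,\alpha}(B_{1/2})}\le C\osc_{B_2}u.
\]
\item $\alpha\le\frac13$, the norm is $C^{1,\frac{2\alpha}{1-\alpha}}$, and $\alpha\le\frac1{\Lambda-1}$.
\end{enumerate}
\end{thm}

Thus a $C^{1,\beta}$ norm, $0<\beta\le1$, yields the exponent
\begin{equation}\label{eq.exponent}
\alpha=\min\left\{\frac{\beta}{2+\beta},\ \frac1{\Lambda-1}\right\},
\end{equation}
and neither term can be improved. The positive half of Theorem \ref{thm.main} comes from an estimate valid for all $C^1$ norms.

\begin{thm}[{\bf Two-point estimate}]\label{thm.two}
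Let $\|\cdot\|$ be $C^1$, and let $u$ be absolutely minimizing in $B_2$ with $H(Du)\le1$ a.e.\ in $B_1$. Then $u\in C^1(B_{1/2})$. If $x,y\in B_{1/2}$ and $\rho\defeq\max\{H(Du(x)),H(Du(y))\}>0$, then
\begin{equation}\label{eq.two}
\rho^{\Lambda-1}\,\omega\left(c\,\frac{|Du(x)-Du(y)|}{\rho}\right)\le C|x-y|.
\end{equation}
\end{thm}

At critical points and at infinity, only $\Lambda$ matters.

\begin{cor}[{\bf Critical points and Liouville theorem}]\label{cor.growth}
Let $\|\cdot\|$ be $C^1$.
\begin{enumerate}[\rm(a)]
\item If $u$ is as in Theorem \ref{thm.two}, $x_0\in B_{1/2}$ and $Du(x_0)=0$, then
\[
|Du(x)|\le C|x-x_0|^{\frac1{\Lambda-1}}\qquad\text{for }x\in B_{1/2}.
\]
\item An absolutely minimizing function in $\R^2$ which is $o\big(|x|^{\frac\Lambda{\Lambda-1}}\big)$ at infinity is affine.
\end{enumerate}
\end{cor}

Both statements are sharp, by the next result.

\begin{thm}[{\bf An extremal solution}]\label{thm.extremal}
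Let $\|\cdot\|$ be $C^1$. There is an absolutely minimizing function $U\in C^1(\R^2)$, positively homogeneous of degree $\frac{\Lambda}{\Lambda-1}$, whose gradient is a homeomorphism of the plane.
\end{thm}

\begin{cor}[{\bf Explicit exponents}]\label{cor.examples}
For the $\ell^q$ norm, $1<q<\infty$, the optimal exponent is
\[
\frac{q-1}{q+1}\quad\text{if }q\le2,\qquad\qquad\frac1{2q-1}\quad\text{if }q\ge2.
\]
For a $C^{1,1}$ norm it is $1/(\max\{4,\Lambda\}-1)$. Among $C^\infty$ norms with positively curved unit circle it has no positive lower bound, and it is less than $\frac13$ for some such norms arbitrarily close, uniformly on $B_1$, to the Euclidean one.
\end{cor}

\begin{rem}[{\bf On the method}]
In the plane, the Legendre transform turns the anisotropic $p$-Laplace equation into a linear one. We do not transform the given solution $v$, whose gradient need not be injective. Instead, we show that
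\[
x\longmapsto x-D\psi(Dv(x))
\]
cannot identify two interior noncritical points when $\psi$ is a small solution of the linear equation. The required smallness is independent of $p$. Upper bounds for the oscillation of $Dv$ then follow from \emph{lower} bounds for the oscillation of $D\psi$, and a two-dimensional space of separated solutions $\psi$ suffices. In the Euclidean case this gives an independent proof of the exponent $\frac13$ of \cite{Xu}.

The hodograph method and its separated solutions are classical for the Euclidean norm; see Aronsson \cite{Ar84} and Iwaniec and Manfredi \cite{IM}, and \cite{Br} for the heat equation that appears when $p=\infty$. Obtaining planar estimates by a topological comparison with explicit solutions is also an old idea, used by Finn and Osserman \cite{FO} for minimal graphs. The proof of Lemma \ref{lem.sturm} follows Sturm's argument for sums of eigenfunctions. Our method is two-dimensional, and says nothing about the optimal exponent for $n\ge3$.
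\end{rem}

Section \ref{sec.approx} introduces the separated solutions and the approximating problems, and proves the injectivity estimate. Section \ref{sec.reg} contains the proof of Theorem \ref{thm.two}, its consequences and the examples. In Section \ref{sec.sharp} we construct extremal solutions, which prove Theorem \ref{thm.extremal} and complete Theorem \ref{thm.main}. The Appendix records the standard results that we use.

\section{Approximation and a basic estimate}\label{sec.approx}

From now on the norm is $C^1$, unless we say otherwise. Functions of bounded variation are taken right-continuous. Let $J$ be the rotation by $\pi/2$ and put $\nu\defeq-J\gamma'$, $\eta\defeq J\gamma$. Then $(\nu,\eta)$ is the basis dual to $(\gamma,\gamma')$, and
\begin{equation}\label{eq.frame}
\nu'=\kappa\eta,\qquad\eta'=-\nu,\qquad\det(\nu,\eta)=1.
\end{equation}
We use the polar coordinates $\xi=\rho\gamma(s)$, in which $D\rho=\nu$ and $Ds=\eta/\rho$ almost everywhere.

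\begin{defi}[{\bf Modes}]
A \emph{mode} is a function $\psi(\xi)=\rho^\lambda f(s)$, where $\lambda>1$ and $f$ solves \eqref{eq.hill} on $\R$. It is defined on sectors, and on the whole plane if $f$ is $\ell$-periodic.
\end{defi}

By \eqref{eq.hill} and \eqref{eq.frame},
\begin{equation}\label{eq.X}
D\psi=\rho^{\lambda-1}X(s),\qquad X\defeq\lambda f\nu+f'\eta,\qquad X'=(\lambda-1)f'\nu.
\end{equation}
The terms containing $\kappa$ cancel in $X'$. Hence $X$ is locally Lipschitz and $\psi$ is $C^1$, even if $\kappa$ has atoms.

Let $f_1,f_2$ be eigenfunctions for $\lambda_1,\lambda_2$, orthonormal in $L^2(\T,\kappa)$, and let $X_i\defeq\lambda_if_i\nu+f_i'\eta$.

\begin{lem}[{\bf Oscillation properties}]\label{lem.sturm}
The following hold.
\begin{enumerate}[\rm(a)]
\item An eigenfunction has exactly two zeros in $\T$ if and only if its eigenvalue is $\lambda_1$ or $\lambda_2$.
\item $\lambda_1>1$.
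\item $X_1(s)$ and $X_2(s)$ are linearly independent for every $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be an eigenfunction for $\lambda_1$ or $\lambda_2$. It has mean zero with respect to $\kappa$, and at each of its zeros $F'$ is continuous and nonzero (see the Appendix). So the number of zeros is finite, even and positive. Suppose that there are at least four. Some nontrivial combination of the restrictions of $F$ to three nodal arcs is orthogonal to $1$ and $f_1$. Its Rayleigh quotient is at most $\lambda_2$, so it is an eigenfunction. But it vanishes on an arc, which is impossible. This proves the ``if'' part of (a).

For (b), let $(a,b)$ be a nodal arc on which $f_1>0$; then $b-a<\ell$. The function $g\defeq\det(\gamma(a),\gamma)$ solves $g''=-\kappa g$, vanishes at $a$ and is positive on $(a,b]$. Integrating by parts,
\[
(1-\lambda_1)\int_{(a,b)}f_1g\,d\kappa=g(b)f_1'(b)<0.
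\]

Next let $E\defeq\operatorname{span}\{1,f_1,f_2\}$, and define $L:E\to E$ by $h''=-\kappa Lh$. Say that a function \emph{alternates} if it takes the strict signs $+,-,+,-$ at four cyclically ordered points of $\T$. We claim that no $h\in E$ alternates. If $h$ alternates, so does $h'$, hence so does $Lh$, and by induction so does $L^nh$. For nonconstant $h$, suitable positive multiples of $L^nh$ converge in the Lipschitz norm to an eigenfunction $F$ as above. A function close to $F$ in that norm has exactly two zeros, and the claim follows. The same convergence shows that no nonzero $h\in E$ vanishes on an arc, since all the $L^nh$ would vanish there too.

For (c), suppose that $\theta_1X_1(s_0)+\theta_2X_2(s_0)=0$, and let $h=\theta_1f_1+\theta_2f_2$. Then $Lh(s_0)=0$ and $h'(s_0)=0$. The function $Lh$ changes sign at most once on $(s_0,s_0+\ell)$, as otherwise $Lh+\varepsilon$ or $Lh-\varepsilon$ would alternate for small $\varepsilon>0$. So $h'$ vanishes at both ends of this interval and changes monotonicity at most once. It therefore has one sign. By periodicity $h$ is constant, whence $\theta_1=\theta_2=0$.

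Finally, let $F$ be an eigenfunction with exactly two zeros, and choose a nonzero $h\in E$ vanishing at both. This $h$ is not identically zero on either nodal arc of $F$. It cannot take the same strict sign on both arcs, since $h+\varepsilon$ or $h-\varepsilon$ would then alternate. Thus $hF$ has one sign and $\int_\T hF\,d\kappa\ne0$. So $F$ is not orthogonal to $E$, which completes (a).
\end{proof}

\subsection{Smooth norms and finite exponents}

In this subsection $H$ is $C^\infty$, $\kappa$ is a positive function and $p\ge3$. Consider
\begin{equation}\label{eq.p}
\dv\big(H(Dv)^{p-1}DH(Dv)\big)=0.
\end{equation}
Weak solutions are $C^1$, and smooth where $Dv\neq0$. There they satisfy $\tr(A(Dv)D^2v)=0$, where
\begin{equation}\label{eq.A}
A(\xi)\defeq D^2(H^p/p)(\xi)=\rho^{p-2}\big((p-1)\,\nu\otimes\nu+\kappa\,\eta\otimes\eta\big).
\end{equation}
The associated linear equation is
\begin{equation}\label{eq.hodo}
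\tr\big(A(\xi)^{-1}D^2\psi(\xi)\big)=0,\qquad\xi\ne0.
\end{equation}
We have $A^{-1}=\rho^{2-p}\big(\frac{\gamma\otimes\gamma}{p-1}+\frac{\gamma'\otimes\gamma'}\kappa\big)$, while $\psi=\rho^mf(s)$ satisfies
\[
D^2\psi\,\gamma\cdot\gamma=m(m-1)\rho^{m-2}f,\qquad D^2\psi\,\gamma'\cdot\gamma'=\rho^{m-2}(f''+m\kappa f).
\]
Hence $\rho^mf(s)$ solves \eqref{eq.hodo} when $f$ solves \eqref{eq.hill} and
\begin{equation}\label{eq.m}
m+\frac{m(m-1)}{p-1}=\lambda.
\end{equation}

Given two $C^1$ functions $\psi_1,\psi_2$ and $\theta\in\R^2$, we write
\begin{equation}\label{eq.sigma}
\Psi_\theta\defeq\theta_1D\psi_1+\theta_2D\psi_2,\qquad
\sigma(\xi,\xi')\defeq\min_{|\theta|=1}|\Psi_\theta(\xi)-\Psi_\theta(\xi')|.
\end{equation}
In the next estimate the constant depends neither on $p$ nor on $H$.

\begin{lem}[{\bf Basic estimate}]\label{lem.basic}
Let $\psi_1,\psi_2\in C^1(\R^2)\cap C^\infty(\R^2\setminus\{0\})$ solve \eqref{eq.hodo}, with $D\psi_i(0)=0$. Let $v\in C^1(\overline B_{3/4})$ solve \eqref{eq.p}, and suppose that $|D\psi_1(Dv)|+|D\psi_2(Dv)|\le N$ in $\overline B_{3/4}$. Then
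\[
\sigma\big(Dv(x),Dv(y)\big)\le10N|x-y|\qquad\text{for all }x,y\in B_{1/2}.
\]
\end{lem}

\begin{proof}
Let $\mathcal S\defeq\{Dv=0\}$. It suffices to treat $x,y\notin\mathcal S$. Indeed, the estimate is trivial if both points lie in $\mathcal S$. If only $y$ does, we apply it to $x$ and to points approaching the first point of $\mathcal S$ on the segment from $x$ to $y$.

Suppose that the estimate fails for some $x,y\notin\mathcal S$; in particular $x\neq y$. The linear map $\theta\mapsto\Psi_\theta(Dv(x))-\Psi_\theta(Dv(y))$ is then invertible, and takes the value $x-y$ at some $\theta$ with $N|\theta|<1/10$. Thus the continuous map
\[
G(z)\defeq z-\Psi_\theta(Dv(z))
\]
satisfies $G(x)=G(y)$ and $|G(z)-z|<1/10$. By homotopy to the identity,
\begin{equation}\label{eq.degree}
\deg(G,B_{3/4},w)=1\qquad\text{for all }w\in B_{3/5}.
\end{equation}
Also $G(z)=z$ on $\mathcal S$.

Outside $\mathcal S$, with $A$ and $D\Psi_\theta$ evaluated at $Dv$,
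\[
A^{-1/2}\,DG\,A^{1/2}=I-\big(A^{-1/2}D\Psi_\theta A^{-1/2}\big)\big(A^{1/2}D^2v\,A^{1/2}\big).
\]
Both factors in parentheses are symmetric trace-free $2\times2$ matrices. Their product therefore acts as multiplication by a complex number, and so does the whole right-hand side. The condition number of $A$ is bounded, so $|DG|^2\le K\det DG$ in $B_{3/4}\setminus\mathcal S$ for some $K=K(H,p)$. By Theorem \ref{thm.open}, $G$ is open or constant on each component of this set.

Let $O$ be the component containing $x$. If $G\equiv w_0$ on $O$, then $O$ lies within distance $1/10$ of $w_0\in B_{3/5}$. Hence $O\subset B_{7/10}$ and $\partial O\subset\mathcal S$. Since $G$ is the identity on $\mathcal S$, we get $\partial O\subset\{w_0\}$, which is absurd for a nonempty bounded open set. So $G$ is open near $x$, and likewise near $y$.

Consequently there is a nonempty open set $W\subset B_{3/5}$ whose points have at least two preimages. The map $G$ is smooth with $\det DG\ge0$ in $B_{3/4}\setminus\partial\mathcal S$, and $G(\partial\mathcal S)=\partial\mathcal S$ is closed and nowhere dense. By Sard's theorem, $W\setminus\partial\mathcal S$ contains a regular value. The degree at that value is at least $2$, contradicting \eqref{eq.degree}.
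\end{proof}

\subsection{Approximation of a general norm}\label{sec.limit}

We return to a $C^1$ norm. Choose $C^\infty$ norms $H_j\to H$ whose unit circles are positively curved and enclose area $\ell$, with $H/2\le H_j\le2H$. The index $j$ marks the objects attached to $H_j$. With compatible starting points, $\gamma_j\to\gamma$ uniformly. The derivatives $\gamma_j'$ are bounded, because $\|\nu_j\|_j=1$. So the masses
\[
\int_\T\kappa_j\,ds=\int_0^\ell\gamma_j'\cdot\big(\gamma_j/|\gamma_j|^2\big)'\,ds
\]
are bounded, and \eqref{eq.kappa} shows that $\kappa_j\to\kappa$ weakly as measures.

Since $W^{1,2}(\T)$ embeds compactly in $C(\T)$, the min-max formula gives
\begin{equation}\label{eq.eig}
\lambda_i^j\to\lambda_i\qquad(i=1,2).
\end{equation}
Along a subsequence, orthonormal eigenfunctions $f_1^j,f_2^j$ converge uniformly to orthonormal eigenfunctions for $\kappa$. We take these limits as our $f_1,f_2$.

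By \eqref{eq.A}, there are constants $C_j\ge1$, independent of $p$, such that
\[
C_j^{-1}H_j^{p-2}I\le A_j\le C_j\,p\,H_j^{p-2}I.
\]
Fix $p_j\ge3$ so large that $C_j^2p_j2^{-p_j}\to0$; in particular $p_j\to\infty$. A continuous weak solution of \eqref{eq.p} for $(H_j,p_j)$ will be called \emph{$j$-harmonic}.

\begin{rem}[{\bf Approximation of modes}]\label{rem.modes}
Let $\psi=\rho^\lambda f$ be a mode. Suppose that $\lambda^j\to\lambda$, $(f^j)''=-\lambda^j\kappa_jf^j$ and $f^j\to f$ locally uniformly. For $f=f_i$ we use the eigenpairs above. In general we may take $\lambda^j=\lambda$ and give $f^j$ the Cauchy data of $f$ at a point that is not an atom of $\kappa$ (see the Appendix).

Let $m_j>1$ solve \eqref{eq.m} for $(p_j,\lambda^j)$, so that $m_j\to\lambda$, and set $\psi^j\defeq\rho^{m_j}f^j(s)$ in the polar coordinates of $H_j$. Then $\psi^j$ solves \eqref{eq.hodo} for $(H_j,p_j)$, and
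\[
D\psi^j=\rho^{m_j-1}\big(X^j+(m_j-\lambda^j)f^j\nu_j\big).
\]
The $X^j$ converge weakly to $X$ and are locally equi-Lipschitz by \eqref{eq.X}. Hence $\psi^j\to\psi$ locally in $C^1$. For periodic modes this convergence includes the origin.
\end{rem}

\begin{lem}[{\bf Approximation of solutions}]\label{lem.approx}
The following hold.
\begin{enumerate}[\rm(a)]
\item A locally uniform limit of $j$-harmonic functions $u_j$ is absolutely minimizing.
\item If $u$ is as in Theorem \ref{thm.two}, there are $j$-harmonic functions $u_j\to u$, uniformly in $B_1$, with $|Du_j|\le C$ in $\overline B_{3/4}$ for all large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\in\R$, the function $a\|x-z\|_j^{(p_j-2)/(p_j-1)}$ is $j$-harmonic for $x\ne z$, since its flux is a multiple of $(x-z)/\|x-z\|_j^2$. Comparing $u_j$ with these functions and letting $j\to\infty$, we obtain comparison with cones. This proves (a), by Theorem \ref{thm.ACJ}.

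For (b), let $u_j$ minimize $\int_{B_1}H_j(Dv)^{p_j}$ with boundary values $u$. Then
\begin{equation}\label{eq.energy}
\int_{B_1}H_j(Du_j)^{p_j}\le\pi2^{p_j}.
\end{equation}
So $(u_j)$ is bounded in $W^{1,3}(B_1)$ and precompact in $C(\overline B_1)$. By (a) and uniqueness, $u_j\to u$.

Fix $M$ such that $|\xi|\ge M$ implies $H(\xi)\ge8$, and thus $H_j(\xi)\ge4$. For $e\in\{\pm e_1,\pm e_2\}$ let $w_j\defeq(\partial_eu_j-M)_+$. On $\{Du_j\ne0\}$ we have
\begin{equation}\label{eq.lin}
\dv\big(A_j(Du_j)D\partial_eu_j\big)=0.
\end{equation}
Test this with $w_j\zeta^2$, where $\zeta\in C_c^\infty(B_1)$ equals $1$ on $B_{7/8}$. On $\{w_j>0\}$ we have $H_j(Du_j)\ge4$ and $w_j\le CH_j(Du_j)$. Together with \eqref{eq.energy}, this gives
\[
4^{p_j-2}\int_{B_{7/8}}\big(|Dw_j|^2+w_j^2\big)\le CC_j^2\,p_j\,2^{p_j}.
\]
By the choice of $p_j$, $w_j\to0$ in $W^{1,2}(B_{7/8})$. By Fubini's theorem and the Sobolev embedding on circles, for large $j$ there is $r_j\in(3/4,7/8)$ with $w_j<1$ on $\partial B_{r_j}$. Testing \eqref{eq.lin} with $(w_j-1)_+\chi_{B_{r_j}}$ shows that $w_j\le1$ in $B_{r_j}$.
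\end{proof}

\section{Theorem \ref{thm.two} and its consequences}\label{sec.reg}

From now on, $\Psi_\theta$ and $\sigma$ are given by \eqref{eq.sigma} with $\psi_i=\rho^{\lambda_i}f_i$. We bound $\sigma$ from below in two lemmas. The first is local and concerns nonzero gradients. The second uses topology and scaling to reach the origin.

The local lemma will also be needed for sharpness, so we state it for any sum of two modes $\psi=\rho^{\mu_1}g_1+\rho^{\mu_2}g_2$. Put $\rho=e^\tau$, regard $\Psi\defeq D\psi$ as a function of $(\tau,s)$, and define
\[
P\defeq\sum_{i=1}^2\mu_i(\mu_i-1)e^{(\mu_i-1)\tau}g_i,\qquad
R\defeq\sum_{i=1}^2(\mu_i-1)e^{(\mu_i-1)\tau}g_i'.
\]
By \eqref{eq.X},
\begin{equation}\label{eq.system}
V\defeq\partial_\tau\Psi=P\nu+R\eta,\qquad\partial_s\Psi=R\nu,\qquad\partial_sR=-P\kappa.
\end{equation}
The functions $\Psi$, $V$ and $P$ are locally Lipschitz. The Jacobian of $\Psi$ in these variables is $-R^2$, so the issue is the behavior near $\{R=0\}$.

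\begin{lem}\label{lem.local}
Suppose that $1<\mu_i\le K$, that $|g_i|+|g_i'|\le K$ on $[s_0-1,s_0+1]$, and that $|V(0,s_0)|\ge1/K$. There are $\varepsilon,c,C>0$, depending only on $K$ and the norm, such that the following hold in $Q\defeq[-\varepsilon,\varepsilon]\times[s_0-\varepsilon,s_0+\varepsilon]$.
\begin{enumerate}[\rm(a)]
\item $|\Psi(z)-\Psi(z')|\ge c\,\omega(c|z-z'|)$ for all $z,z'\in Q$.
\item If $(\tau,a)\in Q$, $R(\tau,a)=0$ and $a<b\le s_0+\varepsilon$, then there is $\tilde\tau$ with $|\tilde\tau-\tau|\le C(b-a)$ and
\[
|\Psi(\tilde\tau,b)-\Psi(\tau,a)|\le C(b-a)\,\kappa\big((a,b)\big)^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbf e\defeq V(0,s_0)/|V(0,s_0)|$. There are $c_0>0$ and a square $Q'$ centered at $(0,s_0)$, both of controlled size, such that
\[
V\cdot\mathbf e\ge\frac1{2K},\qquad|P|+|R|\ge4c_0\quad\text{in }Q',\qquad\osc_{Q'}P\le c_0.
\]
Take $\varepsilon$ much smaller than the side of $Q'$. Let $(\tau,a)\in Q$, $a<b\le s_0+\varepsilon$ and $h\defeq b-a$. The Lipschitz function $\Psi\cdot\mathbf e$ increases in $\tau$ at a definite rate. So its level set through $(\tau,a)$ contains a graph $\{(T(s),s):a\le s\le b\}\subset Q'$ with $T(a)=\tau$ and $|T'|\le C$. Set
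\[
\tilde\tau\defeq T(b),\qquad r(s)\defeq R(T(s),s).
\]

Along this graph the derivative of $\Psi$ is orthogonal to $\mathbf e$, say
\[
VT'+r\nu=\phi\,J\mathbf e\qquad\text{a.e.\ on }(a,b).
\]
The chain rule applies because $\Psi$ is a sum of products of smooth functions of $\tau$ and Lipschitz functions of $s$. Taking the scalar product with $\mathbf e$ gives $|T'|\le C|r|$. Taking the determinant with $V$ gives $\phi=-r^2/(V\cdot\mathbf e)$. Therefore
\begin{equation}\label{eq.int}
c\int_a^br^2\,ds\le|\Psi(\tilde\tau,b)-\Psi(\tau,a)|\le C\int_a^br^2\,ds.
\end{equation}
Moreover $r$ has bounded variation and $dr=-P\,d\kappa+(\partial_\tau R)\,T'\,ds$. Thus, as measures,
\begin{equation}\label{eq.dr}
|dr+P\,d\kappa|\le C|r|\,ds.
\end{equation}

If $r(a)=0$, then \eqref{eq.dr} gives
\[
\sup_{(a,b)}|r|\le C\kappa\big((a,b)\big)+Ch\sup_{(a,b)}|r|.
\]
For small $\varepsilon$ the last term is absorbed, and \eqref{eq.int} proves (b).

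For (a), we first show that
\begin{equation}\label{eq.lower}
\bar r\defeq\Big(\frac1h\int_a^br^2\,ds\Big)^{1/2}\ge c\,k(h/3).
\end{equation}
If $|P|\le2c_0$ in $Q'$, then $|r|\ge2c_0$ and this is clear. Otherwise $P$ has constant sign and $|P|\ge c_0$ in $Q'$. Choose $s_1$ in the first third and $s_2$ in the last third of $(a,b)$ with $|r(s_i)|\le\sqrt3\,\bar r$. By \eqref{eq.dr},
\[
c_0\,k(h/3)\le c_0\,\kappa\big((s_1,s_2]\big)\le|r(s_1)|+|r(s_2)|+C\int_a^b|r|\,ds\le C\bar r,
\]
which is \eqref{eq.lower}.

Now let $z=(\tau,a)$ and $z'=(\tau',b)$ lie in $Q$, with $a\le b$; if $a=b$, put $\tilde\tau=\tau$. Let $\delta\defeq|\Psi(z)-\Psi(z')|$. The component along $\mathbf e$ shows that $\delta\ge c|\tau'-\tilde\tau|$. By \eqref{eq.int} and \eqref{eq.lower}, also $\delta\ge c\,\omega(h/3)-C|\tau'-\tilde\tau|$. Hence
\[
\delta\ge c\big(|\tau'-\tilde\tau|+\omega(h/3)\big).
\]
Since $|z-z'|\le|\tau'-\tilde\tau|+Ch$, one of $|\tau'-\tilde\tau|$ and $h$ is at least $c|z-z'|$. As $\omega$ is nondecreasing and $\omega(t)\le Ct$ for $t\le1$, (a) follows.
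\end{proof}

\begin{lem}\label{lem.global}
For $\theta\ne0$, $\Psi_\theta$ is a homeomorphism of $\R^2$. If $\rho\defeq\max\{H(\xi),H(\xi')\}\in(0,1]$, then
\begin{equation}\label{eq.global}
\sigma(\xi,\xi')\ge c\,\rho^{\Lambda-1}\,\omega\left(c\,\frac{|\xi-\xi'|}\rho\right).
\end{equation}
\end{lem}

\begin{proof}
The family is invariant under scaling:
\begin{equation}\label{eq.scaling}
\Psi_\theta(t\xi)=\Psi_{\theta(t)}(\xi),\qquad\theta(t)\defeq\big(t^{\lambda_1-1}\theta_1,\,t^{\lambda_2-1}\theta_2\big),\quad t>0.
\end{equation}
By Lemma \ref{lem.sturm}(c), $|\Psi_\theta(t\gamma(s))|$ is comparable to $|\theta(t)|$. Since $\lambda_1>1$, $\Psi_\theta$ is a proper map of $\R^2\setminus\{0\}$ into itself.

For the same reasons, $V(0,s)=\sum_i(\lambda_i-1)\theta_iX_i(s)$ is bounded away from zero when $|\theta|=1$. So Lemma \ref{lem.local} applies to $g_i=\theta_if_i$, with one $K$ for all $s_0$ and all $|\theta|=1$. Together with \eqref{eq.scaling}, it shows that $\Psi_\theta$ is locally injective away from $0$. By invariance of domain and properness, $\Psi_\theta$ is a covering map of $\R^2\setminus\{0\}$.

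The winding number of $\Psi_\theta\circ\gamma$ over $[0,2\ell]$ does not depend on $\theta\ne0$, so it equals that of $X_1$. We have $X_1\cdot\gamma=\lambda_1f_1$, and $\det(\gamma,X_1)=f_1'|\gamma|^2$ at the zeros of $f_1$. Hence the angle from $\gamma$ to $X_1$ changes by $-\pi$ between consecutive zeros of $f_1$. There are four zeros in $[0,2\ell)$, so the winding number is $1-2=-1$. The covering therefore has one sheet, and $\Psi_\theta$ is a homeomorphism of the plane.

We prove \eqref{eq.global} first when $H(\xi)=1\ge H(\xi')$. The coordinates $(\tau,s)$ are locally bi-Lipschitz near $\{H=1\}$, so Lemma \ref{lem.local}(a) gives the bound when $|\xi-\xi'|$ is below a fixed threshold. Above that threshold, $\sigma$ has a positive minimum by injectivity and compactness. The general case follows from \eqref{eq.scaling}, because $|\theta(\rho)|\ge\rho^{\Lambda-1}|\theta|$ for $\rho\le1$.
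\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm.two}}]
Let $u_j$ be given by Lemma \ref{lem.approx}(b). Let $\psi_i^j$ approximate $\psi_i$ as in Remark \ref{rem.modes}, and let $\sigma_j$ be the corresponding function \eqref{eq.sigma}. The functions $D\psi_i^j(Du_j)$ are bounded in $\overline B_{3/4}$, uniformly for large $j$. By Lemma \ref{lem.basic},
\[
\sigma_j\big(Du_j(x),Du_j(y)\big)\le C|x-y|\qquad\text{for }x,y\in B_{1/2}.
\]
Now $\sigma_j\to\sigma$ locally uniformly, and $\sigma$ is continuous and positive off the diagonal by Lemma \ref{lem.global}. It follows that $(Du_j)$ is equicontinuous in $B_{1/2}$. Hence $u\in C^1(B_{1/2})$, $Du_j\to Du$ there, and
\[
\sigma\big(Du(x),Du(y)\big)\le C|x-y|.
\]
We conclude by \eqref{eq.global}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm.main}, (iii)$\Rightarrow$(ii)$\Rightarrow$(i)}]
Assume (iii) and let $\beta=2\alpha/(1-\alpha)\le1$. By Lemma \ref{lem.norm}, $\omega(h)\ge ch^{1+2/\beta}=ch^{1/\alpha}$ on bounded intervals. By Theorem \ref{thm.ACJ}, a nonconstant $u$ satisfies the hypothesis of Theorem \ref{thm.two} after division by $C\osc_{B_2}u$. Since $\rho\le1$ and $\Lambda-1\le1/\alpha$, estimate \eqref{eq.two} gives
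\[
|Du(x)-Du(y)|^{1/\alpha}\le C\rho^{\frac1\alpha-(\Lambda-1)}|x-y|\le C|x-y|.
\]
This is (ii), and (i) follows by translation and scaling.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor.growth}}]
For (a), take $y=x_0$ in \eqref{eq.two}; the argument of $\omega$ is then bounded below.

For (b), we may assume that $u$ is nonconstant. By Theorem \ref{thm.ACJ}, $L_t\defeq\sup_{B_t}H(Du)=o(t^{1/(\Lambda-1)})$ as $t\to\infty$. Fix $x,y$ with $\rho=\max\{H(Du(x)),H(Du(y))\}>0$. Theorem \ref{thm.two}, applied to $u(t\,\cdot)/(tL_t)$ for large $t$, yields
\[
\rho^{\Lambda-1}\,\omega\left(c\,\frac{|Du(x)-Du(y)|}{\rho}\right)\le C|x-y|\,\frac{L_t^{\Lambda-1}}t\longrightarrow0.
\]
Thus $Du(x)=Du(y)$.
\end{proof}

\subsection{Examples}

Together with Theorem \ref{thm.main}, the following two examples prove Corollary \ref{cor.examples}.

\begin{example}[{\bf The $\ell^q$ norms}]
Here $H$ is the $\ell^{q'}$ norm, where $q'=q/(q-1)$. Writing $\gamma=(\gamma_1,\gamma_2)$, we have
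\[
\gamma'=\big(-|\gamma_2|^{q'-2}\gamma_2,\ |\gamma_1|^{q'-2}\gamma_1\big),\qquad
\kappa=(q'-1)|\gamma_1\gamma_2|^{q'-2}\,ds.
\]
The $\ell$-periodic functions $f=\gamma_1\gamma_2$ and $g=|\gamma_1|^{q'}-|\gamma_2|^{q'}$ satisfy $f'=g$ and $g'=-2q'|f|^{q'-2}f$. Therefore
\[
f''=-2q\,\kappa f,\qquad g''=-2q'\kappa g.
\]
They are linearly independent, and each has two zeros in $\T$. By Lemma \ref{lem.sturm}(a), $\Lambda=2\max\{q,q'\}$. The $\ell^q$ norm is $C^{1,\beta}$ with $\beta=\min\{1,q-1\}$, and
\[
\frac\beta{2+\beta}=\min\left\{\frac13,\frac1{2q'-1}\right\}\ge\frac1{\Lambda-1}.
\]
So the optimal exponent is $1/(2\max\{q,q'\}-1)$.
\end{example}

\begin{example}[{\bf Smooth norms}]
For a $C^{1,1}$ norm, \eqref{eq.exponent} reads $\alpha=1/(\max\{4,\Lambda\}-1)$. Approximate the $\ell^q$ norm by smooth, positively curved norms as in Section \ref{sec.limit}. By \eqref{eq.eig}, their optimal exponents tend to $1/(2\max\{q,q'\}-1)$. This limit is less than $\frac13$ for every $q\ne2$, however close to $2$, and it tends to $0$ as $q\to\infty$.
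\end{example}

\section{Extremal solutions and sharpness of the exponent}\label{sec.sharp}

Our extremal solutions are Legendre transforms of sums of modes. Since neither these functions nor $H$ need be $C^2$, we verify that they are absolutely minimizing by approximation.

\begin{lem}\label{lem.legendre}
Suppose that either
\begin{enumerate}[\rm(1)]
\item $\psi=\rho^\Lambda f_2$ and $\xi_0=0$, or
\item $\psi$ is as in Lemma \ref{lem.local} and $\xi_0=\gamma(s_0)$.
\end{enumerate}
Then there is an absolutely minimizing $C^1$ function $U$ near $D\psi(\xi_0)$ such that $DU(D\psi(\xi))=\xi$ for $\xi$ near $\xi_0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem.global} or Lemma \ref{lem.local}, $D\psi$ is injective on a small closed disc $\mathcal D$ centered at $\xi_0$. So it has degree $\pm1$ on $\mathcal D$ at all points of a small closed disc $\mathcal B$ centered at $D\psi(\xi_0)$. Approximate each mode as in Remark \ref{rem.modes}. We obtain solutions $\psi^j$ of \eqref{eq.hodo} whose gradients have the same degree for large $j$.

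We claim that $D^2\psi^j(\xi)\xi\ne0$ on $\mathcal D\setminus\{0\}$ for large $j$. In case (1) this vector is $(m_j-1)D\psi^j$, and $f_2^j$ has no common zero with its derivative. In case (2) it converges uniformly to $V$, which does not vanish if $\mathcal D$ is small. A nonzero symmetric matrix satisfying \eqref{eq.hodo} is indefinite, so $\det D^2\psi^j<0$ on $\mathcal D\setminus\{0\}$.

It follows that each $x\in\mathcal B$ has exactly one preimage $\xi_j(x)\in\mathcal D$ under $D\psi^j$. (For $x=0$ in case (1), this holds because $D\psi^j$ vanishes only at the origin.) The maps $\xi_j$ are continuous and converge uniformly to $(D\psi)^{-1}$. Put
\[
U_j(x)\defeq x\cdot\xi_j(x)-\psi^j(\xi_j(x)).
\]
Then $U_j$ is $C^1$ with $DU_j=\xi_j$, and $D^2U_j=(D^2\psi^j)^{-1}$ where $\xi_j\ne0$. For invertible symmetric $2\times2$ matrices,
\[
\tr(AM^{-1})=\frac{\det A}{\det M}\,\tr(A^{-1}M).
\]
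So $U_j$ is $j$-harmonic away from at most one point. That point is removable, since the flux is bounded. By Lemma \ref{lem.approx}(a), the $C^1$ limit $U$ of the $U_j$ is absolutely minimizing.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm.extremal}}]
Let $\psi=\rho^\Lambda f_2$. By Lemma \ref{lem.global}, $D\psi$ is a homeomorphism, and it is positively homogeneous of degree $\Lambda-1$. Hence
\[
U(x)\defeq x\cdot\xi-\psi(\xi),\qquad\xi=(D\psi)^{-1}(x),
\]
is positively homogeneous of degree $\Lambda/(\Lambda-1)$. Near the origin it is the function constructed in Lemma \ref{lem.legendre}. By scaling, it is $C^1$ and absolutely minimizing in every disc, with $DU=(D\psi)^{-1}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm.main}, (i)$\Rightarrow$(iii)}]
Any norm is absolutely minimizing away from the origin. So (i) forces $\|\cdot\|$ to be $C^1$, and the preceding results apply. The gradient of the function in Theorem \ref{thm.extremal} is nonzero and homogeneous of degree $1/(\Lambda-1)$. Hence $\alpha\le1/(\Lambda-1)$.

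Fix $s_0\in\R$. Let $g_1,g_2$ solve \eqref{eq.hill} with $\lambda=2$ and $\lambda=3$ respectively, and with
\[
g_1(s_0)=g_2(s_0)=1,\qquad g_1'(s_0)=2,\qquad g_2'(s_0)=-1.
\]
For $\psi=\rho^2g_1+\rho^3g_2$ we have
\[
P(0,s_0)=8,\qquad R=e^\tau g_1'+2e^{2\tau}g_2'.
\]
In particular $V(0,s_0)\ne0$, so Lemmas \ref{lem.local} and \ref{lem.legendre} apply. In what follows, constants may depend on $s_0$. By (i), $(D\psi)^{-1}$ is $\alpha$-H\"older continuous near $\Psi(0,s_0)$, that is,
\begin{equation}\label{eq.holder}
|z-z'|^{1/\alpha}\le C|\Psi(z)-\Psi(z')|\qquad\text{for }z,z'\text{ near }(0,s_0).
\end{equation}

For $a\ge s_0$ close to $s_0$, set $\tau_a\defeq\log\big(-g_1'(a)/(2g_2'(a))\big)$. Then $R(\tau_a,a)=0$, and $\tau_a\to0$ as $a\downarrow s_0$. By Lemma \ref{lem.local}(b) and \eqref{eq.holder},
\begin{equation}\label{eq.necessary}
(b-a)^{1/\alpha}\le C(b-a)\,\kappa\big((a,b)\big)^2
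\end{equation}
for all intervals $(a,b)$ in a right neighborhood of $s_0$. Prescribing the left derivatives of $g_1,g_2$ at $s_0$ instead, we get \eqref{eq.necessary} in a left neighborhood.

Cover $\T$ by finitely many of the resulting two-sided neighborhoods. Every sufficiently short interval lies in one of them, and at least half of it lies on one side of the corresponding point $s_0$. We conclude that
\[
k(h)\ge c\,h^{\frac{1-\alpha}{2\alpha}}\qquad\text{for all small }h>0.
\]
Since $\kappa(\T)<\infty$, we also have $k(h)\le Ch$. Thus $\frac{1-\alpha}{2\alpha}\ge1$, which means $\alpha\le\frac13$. By Lemma \ref{lem.norm}, the norm is $C^{1,\frac{2\alpha}{1-\alpha}}$.
\end{proof}

\section{Appendix}\label{sec.appendix}

We state here the known results used above, and prove an elementary lemma on norms.

\begin{thm}[{\bf Absolutely minimizing functions, \cite{ACJ}}]\label{thm.ACJ}
Let $\|\cdot\|$ be any norm. A function $u\in C(\Omega)$ is absolutely minimizing if and only if it satisfies comparison with cones: for all open $V\subset\subset\Omega$, $z\notin V$ and $a\in\R$, the function $u-a\|\cdot-z\|$ attains its maximum and its minimum over $\overline V$ on $\partial V$. Moreover:
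\begin{enumerate}[\rm(a)]
\item $\|\cdot\|$ is absolutely minimizing away from the origin;
\item $\Lip(u,B_1)\le C\osc_{B_2}u$ if $u$ is absolutely minimizing in $B_2$;
\item if $\Omega$ is bounded, two absolutely minimizing functions in $C(\overline\Omega)$ that agree on $\partial\Omega$ coincide.
\end{enumerate}
\end{thm}

\begin{thm}[{\bf The approximating equation, \cite{DB,To}}]
Let $H$ be a $C^\infty$ norm with positively curved unit circle and let $p>2$. Weak solutions of \eqref{eq.p} are $C^1$ and, by Schauder theory, $C^\infty$ where the gradient does not vanish.
\end{thm}

The weak comparison principle for \eqref{eq.p} follows from the strict monotonicity of the flux.

\begin{thm}[{\bf Open mapping theorem, \cite[Chapter 5]{AIM}}]\label{thm.open}
Let $O\subset\R^2$ be open and connected. If $G\in C^1(O;\R^2)$ satisfies $|DG|^2\le K\det DG$ for a constant $K>0$, then $G$ is constant or open.
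\end{thm}

We also used the basic theory of \eqref{eq.hill} with a measure coefficient; see \cite[Chapter 11]{At}. For $s\ge s_0$, the equation is equivalent to the Volterra equation
\[
f(s)=f(s_0)+f'(s_0)(s-s_0)-\lambda\int_{(s_0,s]}(s-t)f(t)\,d\kappa(t),
\]
and similarly for $s\le s_0$. The value and one of the one-sided derivatives at a point determine a unique solution on $\R$. It is locally Lipschitz, and $f'$ has locally bounded variation, with jump $-\lambda f(s)\kappa(\{s\})$ at $s$. In particular, $f'$ is continuous and nonzero at every zero of a nontrivial solution. If $\kappa_j\to\kappa$ weakly and $\kappa(\{s_0\})=0$, Gronwall's inequality and the formula above show that solutions with fixed Cauchy data at $s_0$ converge locally uniformly, with locally bounded derivatives.

\begin{lem}[{\bf Smoothness of the norm}]\label{lem.norm}
Let $\|\cdot\|$ be $C^1$ and $0<\beta\le1$. Then $\|\cdot\|$ is $C^{1,\beta}$ if and only if $k(h)\ge ch^{1/\beta}$ for some $c>0$ and all small $h>0$.
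\end{lem}

\begin{proof}
The points of $\{\|x\|=1\}$ at which the gradient of the norm equals $\gamma(s)$ form the segment $I_s\defeq[\nu(s-),\nu(s)]$. Let $a<b$ be close, $x\in I_a$ and $y\in I_b$. By \eqref{eq.frame},
\[
y-x=\int_{[a,b]}\eta\,d\tilde\kappa,
\]
where $0\le\tilde\kappa\le\kappa$ and $\tilde\kappa=\kappa$ on $(a,b)$. As $\eta$ is continuous and does not vanish, $|y-x|$ is comparable to $\tilde\kappa([a,b])$. So the distance between $I_a$ and $I_b$ is comparable to $\kappa((a,b))$, while $|\gamma(b)-\gamma(a)|$ is comparable to $b-a$. The gradient of the norm is uniformly continuous on the unit circle. It is therefore $\beta$-H\"older continuous there exactly when $b-a\le C\kappa((a,b))^\beta$ for all short intervals.
\end{proof}

\end{document}
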